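\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Open Question}
\newcommand{\CW}{\mathrm{CW}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\SDP}{\mathrm{SDP_{CW}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ol}{\overline}

\title{An $O(\sqrt{\log n})$ Approximation for Cutwidth and Pathwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give $O(\sqrt{\log n})$ approximation algorithms for the cutwidth and the pathwidth of a graph. In fact the ratio is $O(\sqrt{\log \mathrm{opt}})$. This improves on the $\log^{1+o(1)}n$ bound of Bansal, Katzelnick and Schwartz and on the recent $O(\log n)$ bound of Anand, and it matches the best ratios known for sparsest cut and treewidth. The main tool is a recursive rounding procedure that loses only a constant factor beyond what it takes to find a single balanced cut. The same procedure gives constant-factor approximations for both problems on planar graphs and on graphs excluding any fixed minor. We also show that integrality gaps for uniform sparsest cut carry over to the semidefinite relaxation that we round.
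\end{abstract}

\section{Introduction}\label{sec:intro}

In a graph layout problem one places the vertices of a graph on a line, and pays for the edges or vertices that cross the gaps between consecutive positions. Paying the total number of crossing edges gives Minimum Linear Arrangement (MLA). Paying for the worst gap gives cutwidth if edges are counted, and pathwidth if vertices are counted. This paper is about the last two problems.

\paragraph{Recursive Partitioning.}
The classical algorithm finds a balanced cut and recurses on the two sides \cite{LR99,BGHK95}. Its ratio is the product of the ratio for balanced cuts and the depth of the recursion. With the algorithms of Arora, Rao and Vazirani \cite{ARV09} and of Feige, Hajiaghayi and Lee \cite{FHL08}, this is $O(\sqrt{\log n})\cdot O(\log n)$.

\paragraph{Min-Sum Objectives.}
For MLA the second factor can be avoided. Building on Rao and Richa \cite{RR05}, Charikar et al.\ \cite{CHKR10} and Feige and Lee \cite{FL07} reached $O(\sqrt{\log n}\log\log n)$. Janfaza and Qaempanah \cite{JQ26} recently obtained $O(\sqrt{\log n})$.

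\paragraph{Min-Max Objectives.}
The first improvement for cutwidth and pathwidth was the ratio $\log n\cdot\exp(O(\sqrt{\log\log n}))$ of Bansal, Katzelnick and Schwartz \cite{BKS24}. Anand \cite{Ana26} lowered it to $O(\log n)$, which is the best previous bound that we know of. Both algorithms round linear programs, and even the strongest LP in \cite{BKS24} has integrality gap $\Omega(\log n)$ \cite{Ana26}. Bansal, Katzelnick and Schwartz also proposed a semidefinite relaxation, $\SDP$, and asked whether it can be rounded within $O(\log^{1/2+\epsilon}n)$ \cite[Open Question 5]{BKS24}.

\subsection{Our Results}\label{sec:results}

We answer this question affirmatively, with $\epsilon=0$. Our algorithms are randomized and run in expected polynomial time.

\paragraph{Minimum Cutwidth.}
Let $G=(V,E)$ have $n$ vertices and positive integer edge capacities. For an ordering $\pi:V\to[n]$, let $\CW_\pi(G)$ be the largest capacity of a cut between a prefix of $\pi$ and its complement. The cutwidth is $\CW(G)=\min_\pi \CW_\pi(G)$.

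\begin{theorem}\label{thm:cw}
There is an efficient $O(\sqrt{\log k})$ approximation algorithm for Minimum Cutwidth, where $k=2+\min\{n,\CW(G)\}$.
\end{theorem}

\paragraph{Simultaneous Approximation for Cutwidth and MLA.}
Let $\mathrm L_\pi(G)$ be the sum of the capacities of the prefix cuts, and let $\mathrm L(G)=\min_\pi \mathrm L_\pi(G)$. Our rounding bounds the cut at each vertex by the fractional cut at that same vertex. It therefore handles both objectives at once, improving the simultaneous guarantee of \cite{BKS24}.

\begin{theorem}\label{thm:sim}
One can efficiently find a single ordering $\pi$ with $\CW_\pi(G)=O(\sqrt{\log n})\cdot\CW(G)$ and $\mathrm L_\pi(G)=O(\sqrt{\log n})\cdot\mathrm L(G)$.
\end{theorem}

\paragraph{Minimum Pathwidth.}
A path decomposition of $G$ is a sequence of vertex sets, called bags, such that each edge lies in some bag and each vertex lies in a nonempty run of consecutive bags. Its width is the largest bag size minus one. The pathwidth $\PW(G)$ is the smallest possible width.

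\begin{theorem}\label{thm:pw}
One can efficiently find a path decomposition of width $O(\sqrt{\log k})\cdot\PW(G)$, where $k=2+\PW(G)$.
\end{theorem}

This is the guarantee known for treewidth \cite{FHL08}.

\paragraph{Better Cuts Give Better Layouts.}
The square root of the logarithm comes entirely from the subroutine that finds one cut. A better subroutine gives a better layout.

\begin{theorem}\label{thm:minor}
For every fixed $h$, cutwidth and pathwidth have efficient constant-factor approximations on $K_h$-minor-free graphs. On these graphs Theorem \ref{thm:sim} also holds with constant factors.
\end{theorem}

\begin{theorem}\label{thm:black}
If sparsest cut with product demands has an efficient $\beta$ approximation on the subgraphs of $G$, then $\CW(G)$ has an efficient $O(\beta)$ approximation.
\end{theorem}

\paragraph{Integrality Gap.}
Finally, we limit how much better $\SDP$ can be rounded.

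\begin{theorem}\label{thm:gap}
The integrality gap of $\SDP$ on capacitated $n$-vertex graphs is $O(\sqrt{\log n})$. Conversely, if the Goemans--Linial relaxation of uniform sparsest cut has gap at least $g>8$ on some $n$-vertex instance, then $\SDP$ has gap $\Omega(g)$ on a capacitated graph with $n^{O(\log g)}$ vertices.
\end{theorem}

A recent preprint \cite{OAI26} gives uniform sparsest cut instances with $g=\Omega(\sqrt{\log n}/(\log\log n)^3)$ for infinitely many $n$. Given that result, $\SDP$ has gap $\Omega(\sqrt{\log N}/(\log\log N)^{7/2})$ on $N$ vertices for infinitely many $N$, so our rounding is optimal up to a power of $\log\log N$. None of our proofs depends on \cite{OAI26}.

\subsection{Overview and Our Approach}\label{sec:overview}

The relaxation of \cite{BKS24}, which builds on the flow metrics of Bornstein and Vempala \cite{BV04}, has a metric $d_x$ for each vertex $x$. It represents the cut at $x$. The key constraint says that among any three vertices, one separates the other two.

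When a recursive algorithm passes to a piece containing $x$, the $d_x$-volume outside that piece is discarded. We charge the edges passing over the piece to this discarded volume. Such charges telescope, so the depth of the recursion does not matter. Rao and Richa \cite{RR05} charge to discarded volume for MLA. The difficulty here is that the charge must succeed for every $x$, and some vertices may discard almost nothing.

\paragraph{Our Approach.}
We work at scales $t$ that double. At scale $t$ we build a hierarchy of sets with boundary $O(t)$, splitting a set whenever its boundary can be divided cheaply. This step follows the standard constructions of tree decompositions \cite{RS95} and of clusters with well-connected boundaries \cite{Rac02}. The hierarchy may be deep, and laying it out recursively would cost $O(t)$ per level.

We stop refining a set as soon as its vertices can pay. The remaining unsplittable sets are called \emph{cores}. Each contains vertices $x$ whose volume lies almost entirely inside it. The three-vertex constraint then implies that among any three disjoint cores, one nearly separates the other two. We deduce that the minimal cores lie along a constant number of paths. Sweeping along these paths lays out the \emph{entire} hierarchy at cost $O(t)$, whatever its depth. A model for this argument is the fact that a tree has large pathwidth only if some vertex has three branches of large pathwidth \cite{EST94}.

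\subsection{Other Related Work}

Groenland, Joret, Nadara and Walczak \cite{GJNW21} approximate pathwidth within $O(\tau\sqrt{\log \tau})$ on graphs of treewidth $\tau$. For planar MLA, \cite{RR05} gives an $O(\log\log n)$ approximation. Anand's $O(\log n)$ bound also covers treedepth and directed layout problems, which we do not treat. Under the Small Set Expansion Hypothesis, neither cutwidth nor pathwidth has a constant-factor approximation on general graphs \cite{WAPL14}. See \cite{Bon26} for recent hardness results on width parameters.

\subsection{Organization}

Section \ref{sec:prelim} defines the relaxation and collects basic tools. Section \ref{sec:cw} gives the rounding algorithm and proves Theorem \ref{thm:cw}. Sections \ref{sec:sim} and \ref{sec:pw} derive Theorems \ref{thm:sim} and \ref{thm:pw}. Section \ref{sec:other} proves Theorems \ref{thm:minor} and \ref{thm:black}, and Section \ref{sec:gap} proves Theorem \ref{thm:gap}. Section \ref{sec:open} lists open problems.

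\section{Notation and Preliminaries}\label{sec:prelim}

To treat both problems together, we work with a hypergraph $H=(U,\cE)$. Its hyperedges are nonempty subsets of $U$, possibly repeated, with positive integer capacities $c_e$. For $F\subseteq\cE$ let $c(F)=\sum_{e\in F}c_e$.

For $A\subseteq U$ write $\ol A=U\setminus A$. We say that $A$ \emph{divides} a set if that set meets both $A$ and $\ol A$. Let $\delta(A)$ be the set of hyperedges divided by $A$, and let $\kappa(A)=c(\delta(A))$. The function $\kappa$ is symmetric and submodular. Let $\cE(A)$ be the set of hyperedges contained in $A$, and let $H[A]=(A,\cE(A))$. Let $\lambda(H)$ be the minimum of $\kappa(A)$ over $\emptyset\ne A\subsetneq U$, with $\lambda(H)=0$ if $|U|=1$.

In an ordering $\pi$ of $U$, a hyperedge $e$ \emph{spans} $x$ if $\min\pi(e)\le\pi(x)\le\max\pi(e)$. The \emph{load} $w_\pi(x)$ is the total capacity of the hyperedges spanning $x$. Let $W(H)=\min_\pi\max_x w_\pi(x)$.

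\paragraph{The Relaxation.}
A \emph{fractional layout} consists, for each $x\in U$, of a semimetric $d_x:U^2\to[0,1]$ and lengths $\ell_x:\cE\to[0,1]$, such that
\begin{align}
d_x(y,z)+d_y(x,z)+d_z(x,y)&\ge1 &&\text{for distinct }x,y,z\in U,\label{eq:triple}\\
\ell_x(e)&\ge d_x(y,z) &&\text{for }x\in U,\ e\in\cE,\ y,z\in e,\label{eq:length}\\
\ell_x(e)&=1 &&\text{for }e\in\cE,\ x\in e.\label{eq:own}
\end{align}
Put $\vol_x(F)=\sum_{e\in F}c_e\ell_x(e)$, and call $b_x=\vol_x(\cE)$ the \emph{fractional load} of $x$. A \emph{vector layout} is a fractional layout with $d_x(y,z)=\frac14\|\bu^x_y-\bu^x_z\|^2$ for some unit vectors $\bu^x_y$. This is a hypergraph version of $\SDP$; the exact relation is given in Section \ref{sec:gap}.

An ordering $\pi$ gives a vector layout with $b_x=w_\pi(x)$. Take $d_x$ to be the cut metric of the prefix ending at $x$, and let $\ell_x$ indicate the hyperedges spanning $x$.

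Vector layouts form a convex set. By semidefinite programming we can minimize $\max_xb_x$ or $\sum_xb_x$ over it, up to additive error $1$. Numerical errors in the constraints are removed by mixing in a little of the solution with pairwise orthogonal vectors, which satisfies \eqref{eq:triple}, the triangle inequalities and semidefiniteness strictly, and then recomputing the lengths.

\paragraph{Cutting Routines.}
Fix $\gamma=1/36$. For a probability distribution $\nu$ on $U$, let $\bar d_x(\nu)=\E\,d_x(y,z)$, where $y,z$ are drawn independently from $\nu$.

\begin{definition}[Cutting Routine]
Let $\alpha\ge1$ and $0<\sigma\le1/2$. An $(\alpha,\sigma)$-cutting routine for a fractional layout receives $x\in U$, $F\subseteq\cE$ and a distribution $\nu$ with $\bar d_x(\nu)>\gamma$. It returns $Z\subseteq U$ with
\[
\nu(Z)\ge\sigma,\qquad \nu(\ol Z)\ge\sigma,\qquad c(\delta(Z)\cap F)\le\alpha\,\vol_x(F).
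\]
\end{definition}

A fractional layout and a cutting routine for $H$ restrict to every $H[A]$. The next lemma is a standard consequence of \cite{ARV09}, and is proved in Appendix \ref{app:arv}.

\begin{lemma}\label{lem:arv}
There is an absolute constant $\sigma>0$ such that every vector layout has an efficient $(O(\sqrt{\log N}),\sigma)$-cutting routine for distributions supported on at most $N$ elements, $N\ge2$.
\end{lemma}

\paragraph{Flows.}
For $X\subseteq A\subsetneq U$ let
\[
\rho_A(X)=\min\{\kappa(B):X\subseteq B\subseteq A\}.
\]
By the max-flow min-cut theorem there is an integral flow of value $\rho_A(X)$ from $X$ to $\ol A$ in which each hyperedge $e$ carries at most $c_e$. It consists of paths $v_0,e_1,v_1,\dots,e_r,v_r$ with $v_{i-1},v_i\in e_i$ and $v_0\in X$. We stop each path at its first element outside $A$. Thus all its hyperedges meet $A$, and its last one is in $\delta(A)$. The \emph{source distribution} of a nonzero flow is the law of $v_0$ for a uniformly random unit of flow.

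For $A,Z\subseteq U$ define
\[
\bd_A(Z)=c(\{e\in\delta(A):e\subseteq Z\}),\qquad \cut_A(Z)=c(\delta(Z)\cap\cE(A)).
\]

\begin{lemma}\label{lem:flow}
Consider a flow as above, with value $f$ and source distribution $\nu$. If the hyperedges of $\delta(Z)$ that meet $A$ have total capacity at most $s$, then $\bd_A(Z)\ge f\nu(Z)-s$.
\end{lemma}
\begin{proof}
At least $f\nu(Z)-s$ units start in $Z$ and avoid $\delta(Z)$. All hyperedges on their paths lie inside $Z$, including the last ones.
\end{proof}

\paragraph{The Cost of a Partition.}
Let $(Q_1,\dots,Q_r)$ be an ordered partition of $S\subseteq U$. A hyperedge of $H[S]$ \emph{passes} $Q_i$ if it meets both $Q_1\cup\dots\cup Q_i$ and $Q_i\cup\dots\cup Q_r$, and is not contained in $Q_i$. The \emph{width} of the ordered partition is the largest total capacity passing one piece.

An unordered partition of $S$ has \emph{cost at most $w$} if some ordered partition of width at most $w$ refines it. Whenever we bound a cost, we also construct such a refinement efficiently.

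\begin{lemma}\label{lem:cost}
Let $\mathcal P$ be a partition of $S$ of cost at most $w$.
\begin{enumerate}
\item[(a)] The restriction of $\mathcal P$ to a subset of $S$ has cost at most $w$.
\item[(b)] If each part of $\mathcal P$ is partitioned at cost at most $w'$, the resulting partition of $S$ has cost at most $w+w'$. In particular, costs are subadditive under common refinement.
\item[(c)] Given an ordering $\pi_P$ of $H[P]$ for each $P\in\mathcal P$, we can find an ordering $\pi$ of $H[S]$ with $w_\pi(x)\le w+w_{\pi_P}(x)$ for all $x\in P\in\mathcal P$.
\end{enumerate}
Moreover, a partition of $S$ into two parts costs at most the capacity of its cut in $H[S]$. A chain of sets, each with $\kappa\le w$, induces a partition of $S$ of cost at most $2w$.
\end{lemma}
\begin{proof}
Let $(Q_i)$ be an ordered refinement of $\mathcal P$ of width at most $w$. For (a), restrict it. For (b) and (c), arrange each $Q_i$ according to the ordered partition, or the ordering, of the part $P\supseteq Q_i$. A hyperedge counted at a position inside $Q_i$ either passes $Q_i$, or lies in $\cE(Q_i)\subseteq\cE(P)$ and is counted at the corresponding position in $P$. For the last two claims, a hyperedge passing $Q_i$ is divided by $Q_1\cup\dots\cup Q_{i-1}$ or by $Q_1\cup\dots\cup Q_i$.
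\end{proof}

\section{Approximation for Minimum Cutwidth}\label{sec:cw}

This section proves the following rounding theorem, and deduces Theorem \ref{thm:cw} from it.

\begin{theorem}\label{thm:round}
Given a fractional layout of $H$ and an $(\alpha,\sigma)$-cutting routine, one can find in polynomial time an ordering $\pi$ with
\[
w_\pi(x)=O(\alpha)\cdot b_x\qquad\text{for every }x\in U.
\]
The routine is called only on distributions supported on $O(\alpha\max_xb_x)$ elements. The implied constants depend only on $\sigma$.
\end{theorem}

\subsection{The Algorithm Setup}

Set
\[
K=\lceil22/\sigma\rceil\ge44,\qquad \Lambda=300K\alpha,\qquad \Gamma=30K^2.
\]
For $x\in U$ and $A\subseteq U$ define
\[
\out_x(A)=\vol_x(\cE\setminus\cE(A)),\qquad \Phi_x(A)=\kappa(A)+\Lambda\,\out_x(A).
\]
The fractional load of $x\in A$ in $H[A]$ is $b_x-\out_x(A)$. Shrinking $A$ can only increase $\out_x(A)$. The function $A\mapsto\mathbf 1[e\not\subseteq A]$ is submodular for each $e$, so $\Phi_x$ is submodular.

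\begin{definition}
Let $t>0$. A nonempty set $S\subseteq U$ is
\begin{itemize}
\item \emph{$t$-paid} if $\Lambda\,\out_x(S)\ge t/2$ for all $x\in S$;
\item \emph{$t$-connected} if $\lambda(H[S])\ge t$;
\item \emph{$t$-safe} if $\kappa(S)\le Kt$, and $\Phi_x(P)\ge t$ whenever $x\in P\subseteq S$.
\end{itemize}
\end{definition}

If $|U|=1$ there is nothing to do. If $H$ is disconnected, we recurse on the two sides of an empty cut and concatenate the results. Otherwise the algorithm is as follows.
\begin{enumerate}
\item \textbf{Start.} Take a minimum cut of $H$. Both of its sides are $t$-safe for $t=\lambda(H)$.
\item \textbf{Decompose.} Partition each $t$-safe set by the procedure of Section \ref{sec:proc}. Each part is labelled $t$-paid, $2t$-connected or $2t$-safe. Repeat this step at scale $2t$ on the parts of the third kind.
\item \textbf{Recurse.} For each part $P$ of the first two kinds, run the whole algorithm on $H[P]$. Combine all the orderings by Lemma \ref{lem:cost}(c).
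\end{enumerate}
Throughout Steps 1 and 2, the functions $\kappa$, $\out_x$ and $\Phi_x$ refer to the same hypergraph $H$. They are redefined only in the recursive calls of Step 3.

\subsection{Splits and Cores}

Fix a scale $t$ and a $t$-safe set $S$. Since $\Phi_x(U)=0$, we have $S\ne U$. A \emph{ball} is a set of the form $\{v\in U:d_y(p,v)\le r\}$ with $y,p\in U$ and $r\ge0$. There are at most $|U|^3$ balls.

\begin{definition}[Split]
A set $Z$ \emph{splits} $A$ if $\min\{\bd_A(Z),\bd_A(\ol Z)\}>2\,\cut_A(Z)$.
\end{definition}

If $Z$ splits $A$, then $A\cap Z$ and $A\setminus Z$ are nonempty. We always have $\kappa(A\cap Z)\le\kappa(A)-\bd_A(\ol Z)+\cut_A(Z)$, and likewise for $A\setminus Z$. So a split satisfies
\begin{equation}\label{eq:split}
\cut_A(Z)+\max\{\kappa(A\cap Z),\kappa(A\setminus Z)\}\le\kappa(A).
\end{equation}

For $A\subseteq S$, consider the elements that keep $A$ from being $t$-paid, and those that keep it from being $2t$-safe:
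\begin{align*}
X(A)&=\{x\in A:\Lambda\,\out_x(A)<t/2\},\\
Y(A)&=\{x\in A:\Phi_x(P)<2t\text{ for some }P\text{ with }x\in P\subseteq A\}.
\end{align*}
We will test the following \emph{core conditions}.
\begin{enumerate}
\item[(C1)] $\rho_A(X(A))>t/2$. When this holds, fix a maximum flow from $X(A)$ to $\ol A$, and let $\nu_A$ be its source distribution.
\item[(C2)] $\rho_A(Y(A))\le Kt/2$.
\item[(C3)] $\bar d_y(\nu_A)\le\gamma$ for every $y\in U$ with $\Lambda\,\out_y(\ol A)<t/2$.
\item[(C4)] No ball splits $A$.
\end{enumerate}
Note that $\out_y(\ol A)$ is the $\ell_y$-volume of the hyperedges that meet $A$. All four conditions can be tested in polynomial time, using submodular minimization to compute $Y(A)$.

\begin{lemma}\label{lem:find}
If $A$ satisfies (C1) but violates one of (C2)--(C4), we can efficiently find a set that splits $A$.
\end{lemma}
\begin{proof}
For (C4) this is immediate.

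Suppose that (C3) fails for $y$. Call the cutting routine on $y$, the hyperedges meeting $A$, and $\nu_A$. The returned set $Z$ cuts capacity at most $s=\alpha t/(2\Lambda)=t/(600K)$ among these hyperedges. By Lemma \ref{lem:flow}, both $\bd_A(Z)$ and $\bd_A(\ol Z)$ are at least $\sigma t/2-s\ge11t/K-s>2s$. So $Z$ splits $A$.

Suppose that (C2) fails. Take a flow from $Y(A)$ to $\ol A$ of value $f>Kt/2$, with source distribution $\nu$. Every path starting in a set $P\subseteq A$ uses $\delta(P)$, so $f\nu(P)\le\kappa(P)$. Each $x\in Y(A)$ lies in such a set with $\kappa(P)<2t$, and hence $\nu(x)<4/K\le1/11$. Three independent samples from $\nu$ are therefore distinct with probability more than $1/2$. Taking expectations in \eqref{eq:triple} gives $\E_{x\sim\nu}\,\bar d_x(\nu)\ge1/6$.

Choose $x\in Y(A)$ with $\bar d_x(\nu)>\gamma$, and $P$ with $x\in P\subseteq A$ and $\Phi_x(P)<2t$. Call the routine on $x$, $\cE\setminus\cE(P)$ and $\nu$. Let $Z_0$ be the result, and put $Z=Z_0\cup P$. Then
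\[
\kappa(Z)\le\kappa(P)+\alpha\,\out_x(P)\le3t.
\]
Both $f\nu(Z)$ and $f\nu(\ol Z)$ are at least $\sigma f-2t>9t$. By Lemma \ref{lem:flow}, both $\bd_A(Z)$ and $\bd_A(\ol Z)$ exceed $6t\ge2\,\cut_A(Z)$.
\end{proof}

\subsection{The Decomposition Procedure}\label{sec:proc}

We partition $S$ by calling $\textsc{Decompose}(S)$. Empty outputs are ignored.

\medskip
\noindent$\textsc{Decompose}(A)$:
\begin{enumerate}
\item[(D1)] If (C1) fails, let $B$ attain $\rho_A(X(A))$. Output $B$ and $A\setminus B$, and return.
\item[(D2)] If one of (C2)--(C4) fails, find a set $Z$ that splits $A$. Call $\textsc{Decompose}$ on $A\cap Z$ and on $A\setminus Z$, and return.
\item[(D3)] Otherwise declare $A$ a \emph{core}. Let $B$ attain $\rho_A(Y(A))$, and output $A\setminus B$. If $|B|\le1$ or $\lambda(H[B])\ge2t$, output $B$ too. If not, call $\textsc{Decompose}$ on the two sides of a minimum cut of $H[B]$.
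\end{enumerate}

Recursive calls are made on disjoint nonempty proper subsets of $A$. So there are fewer than $2|S|$ calls, the outputs partition $S$, and the cores form a laminar family.

Every call has $\kappa(A)\le Kt$. This holds for $S$, it is preserved in (D2) by \eqref{eq:split}, and it is preserved in (D3) because $Kt/2+2t\le Kt$.

\subsection{Analysis}

The procedure has two properties.

\begin{lemma}\label{lem:types}
Every output set is $t$-paid, $2t$-connected or $2t$-safe.
\end{lemma}

\begin{lemma}\label{lem:main}
The partition of $S$ into output sets has cost at most $\Gamma t$.
\end{lemma}

We first derive the theorems from these lemmas.

\begin{proof}[Proof of Theorem \ref{thm:round}]
We prove by induction on $|U|$ that the algorithm achieves
\begin{equation}\label{eq:ind}
w_\pi(x)\le8\Gamma\Lambda\,b_x-2\Gamma\lambda(H)\qquad\text{for all }x\in U.
\end{equation}
If $|U|=1$, then $w_\pi(x)=b_x$ by \eqref{eq:own}. If $H$ is disconnected, \eqref{eq:ind} follows from the induction hypothesis for the two sides. So assume $\lambda(H)\ge1$.

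By \eqref{eq:own} we have $\kappa(\{x\})\le\out_x(\{x\})$. Hence every element $x$ of a $t$-safe set satisfies
\begin{equation}\label{eq:single}
t\le\Phi_x(\{x\})\le2\Lambda\,\out_x(\{x\})\le2\Lambda\,b_x.
\end{equation}
In particular, only $O(\log(\Lambda\max_xb_x))$ scales occur.

We claim that for each $t$-safe set $S$ that is decomposed, the ordering of $H[S]$ has load at most $8\Gamma\Lambda b_x-3\Gamma t$ at each $x\in S$. We use downward induction on $t$. Let $P$ be the output set containing $x$, and consider the load of $x$ in the ordering of $H[P]$.
\begin{itemize}
\item If $P$ is $t$-paid, \eqref{eq:ind} for $H[P]$ bounds it by $8\Gamma\Lambda(b_x-\out_x(P))\le8\Gamma\Lambda b_x-4\Gamma t$.
\item If $P$ is $2t$-connected, \eqref{eq:ind} for $H[P]$ bounds it by $8\Gamma\Lambda b_x-4\Gamma t$.
\item If $P$ is $2t$-safe, the claim at scale $2t$ bounds it by $8\Gamma\Lambda b_x-6\Gamma t$.
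\end{itemize}
By Lemmas \ref{lem:main} and \ref{lem:cost}(c), combining these orderings adds at most $\Gamma t$. This proves the claim.

Apply the claim with $t=\lambda(H)$ to the two sides of the initial minimum cut. Joining them adds at most $\lambda(H)\le\Gamma\lambda(H)$, which gives \eqref{eq:ind}.

The whole algorithm is invoked on fewer than $2|U|$ hypergraphs. Each invocation has polynomially many scales, and the sets decomposed at one scale are disjoint. So the running time is polynomial. Finally, each distribution given to the cutting routine comes from an integral flow of value at most $Kt$. By \eqref{eq:single}, its support has size at most $2K\Lambda\max_xb_x$.
\end{proof}

\begin{corollary}\label{cor:hyper}
One can efficiently approximate $W(H)$ within $O\big(\sqrt{\log(2+\min\{|U|,W(H)\})}\big)$.
\end{corollary}
\begin{proof}
We may assume $W(H)\ge1$. Compute a vector layout with $C=\max_xb_x\le W(H)+1$. Put $\alpha=c_0\sqrt{\log(2+\min\{|U|,C\})}$. Theorem \ref{thm:round} needs a routine only for supports of size $N\le\min\{|U|,O(\alpha C)\}$. If the constant $c_0$ is large enough, the parameter $O(\sqrt{\log N})$ of Lemma \ref{lem:arv} is at most $\alpha$. So all loads in the resulting ordering are $O(\alpha C)$.
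\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cw}]
Take $H=G$. The edges spanning $x$ are those in the prefix cuts just before and just after $x$. Thus $\CW_\pi(G)\le\max_xw_\pi(x)\le2\,\CW_\pi(G)$, and Corollary \ref{cor:hyper} applies.
\end{proof}

We now turn to the two lemmas.

\begin{proof}[Proof of Lemma \ref{lem:types}]
In (D1) we have $\kappa(B)\le t/2$, so $B$ is $t$-paid because $S$ is $t$-safe. The set $A\setminus B$ is $t$-paid because it avoids $X(A)$ and $\out_x(A\setminus B)\ge\out_x(A)$.

In (D3), the set $A\setminus B$ avoids $Y(A)$ and has $\kappa(A\setminus B)\le\kappa(A)+\kappa(B)\le2Kt$. So it is $2t$-safe. If $B$ is output, it is $2t$-connected or a singleton. Singletons in $S$ are $t$-paid by \eqref{eq:single}.
\end{proof}

Put two elements of $S$ in the same \emph{atom} if they belong to exactly the same cores. The main step is the following lemma, proved in Section \ref{sec:sweep}.

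\begin{lemma}\label{lem:atoms}
The partition of $S$ into atoms has cost at most $28K^2t$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:main}]
For a call on $A$, let $\mathcal P(A)$ be the partition of $A$ obtained by halting the recursion at every core and keeping that core as one part. We claim that $\mathcal P(A)$ has cost at most $\kappa(A)+t/2$. If $A$ is a core, the cost is $0$. In case (D1) it is at most $\kappa(B)\le t/2$. In case (D2) the claim follows by induction from \eqref{eq:split} and Lemma \ref{lem:cost}(b).

Now let $A$ be a core. Perform (D3) on $A$, and replace each set $A'$ on which it recurses by $\mathcal P(A')$. This partitions $A$ into output sets and the maximal cores properly contained in $A$. The cost is at most
\[
Kt/2+2t+(Kt+t/2)\le2Kt.
\]

Every atom is either $S$ minus the maximal cores, or a core minus the maximal cores properly contained in it. By Lemma \ref{lem:cost}(a), the output sets therefore partition each atom at cost at most $2Kt$. By Lemmas \ref{lem:atoms} and \ref{lem:cost}(b), the total cost is at most $28K^2t+2Kt\le\Gamma t$.
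\end{proof}

\subsection{Arranging the Cores}\label{sec:sweep}

Let $\eta=3t/\Lambda$, so that $\eta\le t/(100K)$. A core $A$ contains some $x\in X(A)$. If $A\subseteq B\subseteq S$, then $\Lambda\,\out_x(B)<t/2$. Since $S$ is $t$-safe, we get
\begin{equation}\label{eq:thick}
\kappa(B)>t/2\qquad\text{whenever $B\subseteq S$ contains a core.}
\end{equation}

A set \emph{separates} two cores if it contains one of them and is disjoint from the other.

\begin{definition}[Cut Through a Core]
A \emph{cut through} a core $M$ is a set $Z\subseteq U$ that divides no core disjoint from $M$, and satisfies $c(\delta(Z)\setminus\cE(M))\le3\eta$.
\end{definition}

\begin{lemma}\label{lem:three}
Among any three disjoint cores, there is one such that a cut through it separates the other two.
\end{lemma}
\begin{proof}
We find a ball that nearly works, and then correct it.

\emph{Finding the ball.} Sample one element from the distribution $\nu_A$ of each of the three cores, independently, and take expectations in \eqref{eq:triple}. One of the three terms has mean at least $1/3$. So we can name the cores $A_1,M,A_2$ and fix $y\in X(M)$ such that
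\[
\E\,d_y(x_1,x_2)\ge1/3\qquad\text{for }x_1\sim\nu_{A_1},\ x_2\sim\nu_{A_2}.
\]
As $M\subseteq\ol{A_i}$, we have $\Lambda\,\out_y(\ol{A_i})\le\Lambda\,\out_y(M)<t/2$. By (C3) there are elements $p_i$ with $\E\,d_y(p_i,x_i)\le\gamma$. Hence $d_y(p_1,p_2)\ge1/3-2\gamma$. By Markov's inequality, at least half of $\nu_{A_i}$ lies within distance $2\gamma$ of $p_i$.

For every $r\in[2\gamma,1/3-4\gamma)$, the ball $Z=\{v:d_y(p_1,v)\le r\}$ therefore has $\nu_{A_1}(Z)\ge1/2$ and $\nu_{A_2}(\ol Z)\ge1/2$. This interval has length $1/6$. By \eqref{eq:length}, for uniformly random $r$ the ball divides $e$ with probability at most $6\ell_y(e)$. Fix $r$ such that
\begin{equation}\label{eq:ball}
c(\delta(Z)\setminus\cE(M))\le6\,\out_y(M)\le\eta.
\end{equation}

\emph{Assigning sides.} Let $A$ be any core disjoint from $M$. By \eqref{eq:ball}, the hyperedges of $\delta(Z)$ that meet $A$ have capacity at most $\eta$. So \eqref{eq:thick} gives $\bd_A(Z)+\bd_A(\ol Z)>t/2-\eta>4\eta$. By (C4), the smaller of these two terms is at most $2\,\cut_A(Z)\le2\eta$. Thus exactly one $T\in\{Z,\ol Z\}$ has $\bd_A(T)>2\eta$. We call it the \emph{side} of $A$. It satisfies
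\begin{equation}\label{eq:side}
\bd_A(\ol T)\le2\,\cut_A(Z)\le2\eta.
\end{equation}
By Lemma \ref{lem:flow}, $\bd_{A_1}(Z)$ and $\bd_{A_2}(\ol Z)$ exceed $t/4-\eta>2\eta$. So $A_1$ and $A_2$ have opposite sides.

Nested cores $A'\subseteq A$ that are disjoint from $M$ have the same side. Indeed, suppose that $A'$ has side $T$ and $A$ has side $\ol T$. By \eqref{eq:thick} there is a flow of value more than $t/2$ from $A'$ to $\ol A$. Each of its paths uses both $\delta(A')$ and $\delta(A)$. Each path also uses $\delta(Z)$, or has all its hyperedges in $T$, or has all of them in $\ol T$. Hence
\[
t/2<\eta+\bd_A(T)+\bd_{A'}(\ol T)\le5\eta,
\]
a contradiction.

\emph{Correcting the ball.} The maximal members among the cores disjoint from $M$ are pairwise disjoint. Obtain $Z^*$ from $Z$ by moving each of them entirely to its side. Then $Z^*$ divides no core disjoint from $M$, and it separates $A_1$ from $A_2$.

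A hyperedge in $\delta(Z^*)\setminus\delta(Z)$ belongs to $\delta(A)$ for some moved core $A$, and it lies entirely in the side opposite to that of $A$. By \eqref{eq:side} and \eqref{eq:ball}, such hyperedges have total capacity at most $2\sum_A\cut_A(Z)\le2\eta$. So $Z^*$ is a cut through $M$.
\end{proof}

The inclusion-minimal cores are pairwise disjoint. Call two of them \emph{equivalent} if they are not separated by any set $Z$ that has $\kappa(Z)\le6\eta$ and divides no minimal core. This is an equivalence relation.

\begin{lemma}\label{lem:classes}
There are fewer than $4K$ equivalence classes.
\end{lemma}
\begin{proof}
Suppose that $M_1,\dots,M_{4K}$ are pairwise inequivalent, and fix a witnessing cut for each pair. Let $C_i$ be the intersection of the sides containing $M_i$, over the pairs that involve $i$. The sets $C_i$ are disjoint, and $\kappa(C_i)\le24K\eta\le t/4$.

By \eqref{eq:thick}, $\kappa(C_i\cap S)>t/2$. A hyperedge in $\delta(C_i\cap S)\setminus\delta(C_i)$ is contained in $C_i$ and belongs to $\delta(S)$. So $\bd_S(C_i)>t/4$ for each $i$. Summing gives $\kappa(S)>Kt$, a contradiction.
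\end{proof}

For distinct $A,M,B$ in one class, write $[A,M,B]$ if some cut through $M$ separates $A$ from $B$. We then call $M$ a \emph{middle} of the triple.

\begin{lemma}\label{lem:order}
Each class can be listed as $M_1,\dots,M_m$ so that $[M_i,M_j,M_k]$ holds exactly when $j$ lies between $i$ and $k$.
\end{lemma}
\begin{proof}
Assume $m\ge3$. Every triple has a middle by Lemma \ref{lem:three}. The middle is unique. Indeed, suppose that $Z$ witnesses $[A,M,M']$ and $Z'$ witnesses $[A,M',M]$. By taking complements we may assume that both contain $A$. Then $Z\cap Z'$ contains $A$, is disjoint from $M$ and $M'$, and divides no minimal core. It divides no hyperedge of $\cE(M)\cup\cE(M')$, so $\kappa(Z\cap Z')\le6\eta$. This contradicts the equivalence of $A$ and $M$.

A cut through $M$ divides no other minimal core. So for distinct $A,B,C,M$,
\begin{equation}\label{eq:hunt}
[A,M,B]\quad\Longrightarrow\quad[A,M,C]\ \text{ or }\ [C,M,B].
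\end{equation}
These are Huntington's postulates for betweenness on a line \cite{Hun24}. We include the short derivation of the order.

Fix $R$ in the class, and write $A<_RB$ if $[R,A,B]$. This relation is antisymmetric, since middles are unique. Suppose that $A<_RB<_RC$. Applying \eqref{eq:hunt} to $[R,B,C]$ and $A$ gives $[A,B,C]$, because $[R,B,A]$ is false. Applying it to $[R,A,B]$ and $C$ then gives $[R,A,C]$, because $[C,A,B]$ is false. So $<_R$ is a strict partial order, and $A<_RB<_RC$ implies $[A,B,C]$.

Let $M_1\ne R$ be maximal for $<_R$. If $[A,M_1,B]$ held for some $A,B$, then $[R,M_1,A]$ or $[R,M_1,B]$ would hold, either directly or by \eqref{eq:hunt}. This contradicts maximality, so $M_1$ is never a middle. Hence $<_{M_1}$ is a total order on the other members. List them in this order as $M_2,\dots,M_m$. Then $[M_i,M_j,M_k]$ holds for all $i<j<k$, and uniqueness of middles completes the proof.
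\end{proof}

The classes and their orders can be computed by minimum cuts. One contracts the cores that must not be divided and, for a cut through $M$, deletes $\cE(M)$.

\begin{proof}[Proof of Lemma \ref{lem:atoms}]
Fix a class $M_1,\dots,M_m$, ordered as in Lemma \ref{lem:order}. For a core $A$ let $I(A)=\{i:M_i\subseteq A\}$. If $j\notin I(A)$, then $A$ is disjoint from $M_j$ by laminarity and minimality. Let $\mathcal L$ be the family of cores with $I(A)\ne\emptyset$. We construct a partition of $S$ of cost at most $7Kt$ such that no member of $\mathcal L$ divides a part.

For $j\in[m]$ let
\[
L_j=\bigcup\{A\in\mathcal L:\max I(A)<j\},\qquad R_j=\bigcup\{A\in\mathcal L:\min I(A)>j\}.
\]
Call a set $B$ \emph{feasible for $j$} if $L_j\subseteq B\subseteq\ol{R_j}$.

Let $1<j<m$. Take a cut $Z$ through $M_j$ that contains $M_1$ and avoids $M_m$. By Lemma \ref{lem:order}, it contains all $M_i$ with $i<j$ and avoids all $M_i$ with $i>j$. It divides no core $A$ with $j\notin I(A)$. This has two consequences. First, no such $I(A)$ has members on both sides of $j$. As $j$ was arbitrary, each $I(A)$ is an interval. Second, $Z\cup M_j$ is feasible for $j$, and $\kappa(Z\cup M_j)\le3\eta+Kt$. For $j=1$ and $j=m$, the sets $\emptyset$ and $U$ respectively are feasible.

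Let $B_j$ be an inclusion-minimal minimizer of $\kappa$ among the sets feasible for $j$. Then $\kappa(B_j)\le Kt+3\eta$ and $B_1=\emptyset$. We have $L_j\subseteq L_{j+1}$ and $R_j\supseteq R_{j+1}$. So $B_j\cap B_{j+1}$ is feasible for $j$, and $B_j\cup B_{j+1}$ is feasible for $j+1$. By submodularity,
\[
\kappa(B_j\cap B_{j+1})\le\kappa(B_j)+\kappa(B_{j+1})-\kappa(B_j\cup B_{j+1})\le\kappa(B_j).
\]
Minimality of $B_j$ now gives $B_j\subseteq B_{j+1}$. Put $B_{m+1}=U$. The sets $D_j=S\cap(B_{j+1}\setminus B_j)$, for $j\in[m]$, partition $S$ at cost at most $2(Kt+3\eta)\le3Kt$.

If $A\in\mathcal L$ meets $D_j$, then $\max I(A)\ge j$ and $\min I(A)\le j+1$. Since $I(A)$ is an interval, it contains $j$ or $j+1$. The cores containing a given minimal core form a chain. So the members of $\mathcal L$ that meet $D_j$ lie in at most two chains of sets with $\kappa\le Kt$. Partitioning $D_j$ by both chains costs at most $4Kt$. By Lemma \ref{lem:cost}(b), we obtain the required partition of cost at most $7Kt$.

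Finally, take the common refinement of these partitions over all classes. By Lemma \ref{lem:classes}, its cost is at most $28K^2t$. Every core contains a minimal core, so no core divides a part of this refinement. It therefore refines the partition into atoms.
\end{proof}

\section{Simultaneous Approximation for Cutwidth and MLA}\label{sec:sim}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
An edge $uv$ spans $|\pi(u)-\pi(v)|+1$ vertices, so
\[
\mathrm L_\pi(G)\le\sum_xw_\pi(x)\le2\,\mathrm L_\pi(G).
\]
Compute one vector layout minimizing $\max_xb_x$ and another minimizing $\sum_xb_x$, each up to additive error $1$. Denote their loads by $b'_x$ and $b''_x$. We need a single layout that is good for both objectives.

Round the two layouts by Theorem \ref{thm:round} and Lemma \ref{lem:arv}. This gives orderings $\pi'$ and $\pi''$ with
\[
C:=\CW_{\pi'}(G)=O(\sqrt{\log n})\,\CW(G),\qquad \sum_xw_{\pi''}(x)=O(\sqrt{\log n})\,\mathrm L(G).
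\]
Break $\pi''$ at every prefix whose cut has capacity at most $C$. Keep the resulting intervals in order, and rearrange each of them according to $\pi'$. Call the new ordering $\pi$.

At most $2C$ capacity passes any interval, and the edges inside an interval add at most $2C$ to a load. So $w_\pi(x)\le4C$ for all $x$. If the interval of $x$ is a singleton, then $w_\pi(x)=w_{\pi''}(x)$. Otherwise one of the two prefix cuts of $\pi''$ next to $x$ exceeds $C$, and so $w_\pi(x)\le4C\le4w_{\pi''}(x)$. Both bounds follow.
\end{proof}

\section{Approximation for Pathwidth}\label{sec:pw}

Pathwidth fits our framework through the usual exchange of vertices and edges.

\begin{proof}[Proof of Theorem \ref{thm:pw}]
Isolated vertices can be given their own bags, so assume there are none. Let $U=E(G)$. For each vertex $v$, create a hyperedge $e_v$ of capacity $1$ consisting of the edges incident with $v$. Call this hypergraph $H$.

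Given an ordering $\pi$ of $U$, form the bag $\{v:e_v\text{ spans }x\}$ for each $x\in U$, in the order $\pi$. The bag of $x$ contains both ends of $x$, and each vertex lies in consecutive bags. So this is a path decomposition of width $\max_xw_\pi(x)-1$.

Conversely, given a path decomposition, assign each edge to a bag containing it, and sort the edges by their bags. If $e_v$ spans $x$, then $v$ lies in a bag at or before that of $x$ and in a bag at or after it. Hence $v$ lies in the bag of $x$.

Thus $W(H)=\PW(G)+1\le2\,\PW(G)$, and Corollary \ref{cor:hyper} gives the theorem.
\end{proof}

\section{Other Cutting Routines}\label{sec:other}

\subsection{Excluded Minors}

We use the decomposition of Klein, Plotkin and Rao \cite{KPR93} in its padded form \cite{Rao99,FT03}. For every $h$ there is $\epsilon_h>0$ with the following property. Given a $K_h$-minor-free graph with nonnegative edge lengths and $\Delta>0$, one can efficiently sample a partition into parts of diameter at most $\Delta$ in the shortest path metric. For each vertex, the ball of radius $\epsilon_h\Delta$ around it lies in one part with probability at least $1/2$.

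\begin{proof}[Proof of Theorem \ref{thm:minor}]
Assume $h\ge4$. For both cutwidth and pathwidth, the incidence graph of $H$ is a subdivision of $G$, and so is $K_h$-minor-free. We give an $(O_h(1),\gamma/32)$-cutting routine for every fractional layout. Using it in place of Lemma \ref{lem:arv} proves the theorem.

Given $x,F,\nu$, give each incidence $(v,e)$ length $\ell_x(e)/2$. Let $d'$ be the shortest path metric. Then $d'\ge d_x$ on $U$ by \eqref{eq:length}, and each hyperedge $e$ has $d'$-diameter at most $\ell_x(e)$. Sample a partition with $\Delta=\gamma/2$, and select each part independently with probability $1/2$. Let $L$ be the set of elements in selected parts, and let $R=\{z\in U:d'(z,L)>\epsilon_h\Delta\}$.

Since $\bar d_x(\nu)>\gamma$ and $d_x\le1$, independent $y,z\sim\nu$ satisfy $d_x(y,z)>\Delta$ with probability at least $\gamma/2$. Such a pair always lies in different parts, so $y\in L$ and $z\in R$ with probability at least $1/8$. Thus $\E[\nu(L)\nu(R)]\ge\gamma/16$. After an expected constant number of trials, $\nu(L)\nu(R)\ge\gamma/32$.

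Let $Z=\{v\in U:d'(v,L)\le r\}$ with $r$ uniform in $[0,\epsilon_h\Delta)$. Then $Z$ contains $L$ and avoids $R$, and $\E\,c(\delta(Z)\cap F)\le\vol_x(F)/(\epsilon_h\Delta)$. Return the best threshold.
\end{proof}

\subsection{A Reduction to Sparsest Cut}

Suppose that for every $F\subseteq\cE$ and all nonnegative weights $\mu$ on $U$ we can minimize
\[
\frac{c(\delta(T)\cap F)}{\mu(T)\,\mu(\ol T)}
\]
over $T\subseteq U$ within a factor $\beta$. We show how to approximate $W(H)$ within $O(\beta)$. For $H=G$ this is Theorem \ref{thm:black}. The hypergraph of Section \ref{sec:pw} gives the analogue for pathwidth. The proof uses the round-or-cut method \cite{CFLP00}.

\begin{proof}[Proof of Theorem \ref{thm:black}]
Given a fractional layout, we try to implement a $(144\beta,\sigma)$-cutting routine with $\sigma=\gamma/4$. On input $x,F,\nu$, start with $Z=\emptyset$. While $\nu(Z)<\sigma$, do the following.

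Let $\mu$ equal $\nu$ outside $Z$ and $0$ on $Z$. Then $\sum_{y,z}\mu(y)\mu(z)d_x(y,z)\ge\gamma-2\sigma=\gamma/2$. Find a $\beta$-approximate sparsest cut $T$, with ratio $\phi$ and $0<\mu(T)\le\mu(\ol T)$. Every cut has ratio at least $\phi/\beta$. So the layout of every ordering satisfies the linear inequality
\begin{equation}\label{eq:valid}
\vol_x(F)\ge\frac{\phi}{2\beta}\sum_{y,z}\mu(y)\mu(z)d_x(y,z).
\end{equation}
If our fractional layout violates \eqref{eq:valid}, abort and report the inequality. Otherwise $\phi\le144\beta\,\vol_x(F)$, so $c(\delta(T)\cap F)\le144\beta\,\vol_x(F)\,\mu(T)$. Add $T$ to $Z$.

The loop ends within $|U|$ rounds, with $\sigma\le\nu(Z)\le\sigma+1/2$. The values $\mu(T)$ sum to $\nu(Z)\le1$, so $c(\delta(Z)\cap F)\le144\beta\,\vol_x(F)$.

Now fix an integer $C$. Run the ellipsoid method \cite{GLS88} on the $0/1$ polytope spanned by the layouts of orderings with maximum load at most $C$. At each query point, check the linear constraints of a fractional layout and the constraints $b_x\le C$. If they all hold, run Theorem \ref{thm:round} with the routine above. It returns either an ordering of maximum load $O(\beta C)$, or a violated inequality \eqref{eq:valid}. These inequalities have polynomial encoding length, since each $\nu$ comes from an integral flow. So in polynomial time we either find such an ordering or conclude that $C<W(H)$. Binary search on $C$ completes the proof.
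\end{proof}

\section{The Integrality Gap}\label{sec:gap}

The relaxation $\SDP$ of \cite{BKS24} asks for unit vectors $\bu^x_y$ such that each $d_x(y,z)=\frac14\|\bu^x_y-\bu^x_z\|^2$ is a semimetric, \eqref{eq:triple} holds, and
\begin{equation}\label{eq:pair}
d_x(x,y)+d_y(x,y)\ge1\qquad\text{for }x\ne y.
\end{equation}
It minimizes $C=\max_x\sum_{yz\in E}c_{yz}d_x(y,z)$. It also requires vectors with different superscripts to be orthogonal, which can always be arranged.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
\emph{Upper bound.} Merge parallel edges. By \eqref{eq:pair}, every edge has capacity at most $2C$. Let $x$ have capacitated degree $q>0$, and sample three neighbors $y_1,y_2,y_3$ independently in proportion to capacity. They are distinct with probability at least $1-6C/q$. Also $\E\,d_{y_1}(y_2,y_3)\le2\,\E\,d_{y_1}(x,y_2)\le2C/q$. So \eqref{eq:triple} gives $q\le12C$.

Set $\ell_x(yz)=1$ for edges at $x$, and $\ell_x(yz)=d_x(y,z)$ for the others. This is a vector layout with $b_x\le13C$. Theorem \ref{thm:round} and Lemma \ref{lem:arv} give $\CW(G)=O(\sqrt{\log n})\,C$.

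\emph{Preparing the sparsest cut instance.} After scaling, a gap instance provides a capacitated graph $G$ on $[n]$ and a squared Euclidean semimetric $d$ with three properties. We have $\sum_{uv\in E}c_{uv}d(u,v)\le1$. The mean distance between two independent uniform vertices is $1$. Every set of $pn$ vertices has cut capacity at least $gp(1-p)$. These properties survive capping each capacity at $g$, so assume that the total capacity is at most $gn^2$.

No ball $B$ of radius $1/4$ contains half the vertices. Otherwise $f(v)=d(v,B)$ has mean at least $1/4$, and each set $\{f>s\}$ with $s\ge0$ has at most $n/2$ vertices. This would give
\[
1\ge\int_0^\infty c(\delta(\{f>s\}))\,ds\ge\frac g2\,\E f\ge\frac g8>1.
\]
By Schoenberg's theorem, $e^{-d}$ is positive semidefinite whenever $d$ is squared Euclidean. So $d'=1-e^{-d}$ is a squared Euclidean semimetric. It satisfies $d'\le\min\{1,d\}$, and $\E_v\,d'(u,v)\ge(1-e^{-1/4})/2>0.11$ for every $u$.

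\emph{The graph.} We use a variant of the Cartesian power of $G$; see \cite{ST11} for cuts and relaxations in such powers. Let $k=\lceil c_1\log g\rceil\ge100$, where $c_1$ is a large constant. The graph $G'$ has a \emph{terminal} for each point of $[n]^k$. For each of the $kn^{k-1}$ axis-parallel lines it has a new copy of $G$, with capacities multiplied by $n^{1-k}$. Vertex $j$ of this copy is joined to the $j$th terminal of the line by a \emph{link} of capacity $gn^{-k}$. In all there are $(k+1)n^k$ vertices.

\emph{Its cutwidth is large.} Every ordering has a prefix containing exactly $\lfloor n^k/2\rfloor$ terminals. Suppose this prefix contains a fraction $p$ of the terminals of a line, and a fraction $p'$ of the corresponding copy. That copy and its links contribute at least
\[
gn^{1-k}\big(p'(1-p')+|p-p'|\big)\ge gn^{1-k}p(1-p)
\]
to the cut. Sum over all lines. By the Efron--Stein inequality, the sum is at least $g$ times the variance of the indicator of the prefix on $[n]^k$. Hence $\CW(G')\ge g/5$.

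\emph{Its SDP value is small.} Give each vertex of a copy the coordinates of its terminal, and let $D(y,z)=\frac1k\sum_id'(y_i,z_i)$. This is a squared Euclidean semimetric. The capacity-weighted sum of the $D$-lengths of all edges is at most $1$.

A \emph{block} is a copy of $G$ or a single terminal. It has diameter at most $1/k\le0.01$. Put $r=0.04$, and call a block \emph{near} $x$ if it has a vertex within distance $2r$ of $x$. Define an equivalence relation $\sim_x$ whose classes are the single vertices of the block of $x$, the other blocks near $x$, and the union of all remaining blocks.

An edge between different classes either lies in the block of $x$, or is a link whose terminal is within distance $0.09$ of $x$. By Hoeffding's inequality, at most an $e^{-k/1250}$ fraction of the terminals are that close. So these edges have total capacity at most $gn^{3-k}+kge^{-k/1250}$. This is at most $1$ when $c_1$ is large. These edges include all edges at $x$ and all edges leaving its block.

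Let $p_x$ be the indicator of the block of $x$, and let $h_x(y)=\min\{1,\max\{0,D(x,y)/r-1\}\}$. Define
\[
d_x(y,z)=\tfrac38\big(1-e^{-75D(y,z)}\mathbf 1[y\sim_xz]\big)+\tfrac18|p_x(y)-p_x(z)|+\tfrac18|h_x(y)-h_x(z)|.
\]
Each of the three terms is a semimetric. By the two capacity bounds above, each contributes $O(1)$ to the objective. Also
\[
1-2d_x(y,z)=\tfrac34e^{-75D(y,z)}\mathbf 1[y\sim_xz]+\tfrac18\big(1-2|p_x(y)-p_x(z)|\big)+\tfrac18\big(1-2|h_x(y)-h_x(z)|\big).
\]
The first kernel is positive semidefinite by the theorems of Schoenberg and Schur. The other two are averages of rank-one kernels of $\pm1$ threshold functions. The diagonal is $1$, so $d_x$ comes from unit vectors.

To check \eqref{eq:triple}, take distinct $x,y,z$. Say that $z$ \emph{confuses} $x$ and $y$ if $x\sim_zy$ and $D(x,y)\le r$. If none of the three confuses the other two, the left side of \eqref{eq:triple} is at least $\frac98(1-e^{-3})>1$. Otherwise, say $z$ confuses $x$ and $y$. There are two cases.
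\begin{itemize}
\item The vertices $x,y$ share a block, which does not contain $z$. Then $y\not\sim_xz$ and $|p_x(y)-p_x(z)|=1$.
\item Neither of their blocks is near $z$. Then $h_x(y)=0$ and $h_x(z)=1$. The block of $y$ is near $x$ and does not contain $z$, so again $y\not\sim_xz$.
\end{itemize}
In both cases $d_x(y,z)\ge1/2$. By symmetry $d_y(x,z)\ge1/2$, and \eqref{eq:triple} follows.

Finally, replace each $\bu^x_x$ by a new unit vector orthogonal to all others. Then $d_x(x,y)=1/2$ for $y\ne x$, so \eqref{eq:pair} holds. The triangle inequalities still hold because $d_x\le1$, and \eqref{eq:triple} is unaffected. The objective grows by at most $1$. So $\SDP$ has value $O(1)$ on $G'$, and its gap is $\Omega(g)$.
\end{proof}

\section{Open Problems and New Directions}\label{sec:open}

Theorem \ref{thm:gap} limits one relaxation, and it is not a hardness result. By Theorem \ref{thm:black}, an $o(\sqrt{\log n})$ approximation for sparsest cut with product demands would give one for cutwidth. We do not know a polynomial-time converse.

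\begin{question}
Do cutwidth and uniform sparsest cut have the same polynomial-time approximability, up to constant factors?
\end{question}

Our splitting and correction steps rely on the symmetry of $\kappa$. The sweep in Section \ref{sec:sweep} relies on the fact that a linear order can pass through many separators while paying for only a few at a time. So the argument does not apply as it stands to directed layouts or to treedepth.

\begin{question}
Can the $O(\log n)$ ratios of \cite{Ana26} for Minimum Storage, Minimum Register Sufficiency and treedepth be improved to $O(\sqrt{\log n})$?
\end{question}

\appendix

\section{Proof of Lemma \ref{lem:arv}}\label{app:arv}

We use the structure theorem of Arora, Rao and Vazirani \cite[Theorem 1]{ARV09}. For every $\gamma'>0$ there are $\sigma',c'>0$ with the following property. Let $\bu_1,\dots,\bu_m$ be unit vectors, not necessarily distinct. Suppose that $d(i,j)=\frac14\|\bu_i-\bu_j\|^2$ satisfies the triangle inequality and has average at least $\gamma'$ over $[m]^2$. Then a randomized polynomial-time algorithm finds sets $L,R\subseteq[m]$, each of size at least $\sigma'm$, with $d(L,R)\ge c'/\sqrt{\log m}$. The output can be checked, so we may repeat the algorithm until it succeeds.

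\begin{proof}[Proof of Lemma \ref{lem:arv}]
Given $x,F,\nu$, take $\lfloor144N\nu(v)\rfloor$ copies of each vector $\bu^x_v$. Rounding down loses mass at most $1/144$. So the number $m$ of copies lies in $[143N,144N]$, and their average distance is at least $\gamma-2/144=1/72$.

Apply the theorem with $\gamma'=1/72$. It gives $L,R\subseteq U$ with $\nu(L),\nu(R)\ge\sigma'/2$ and $d_x(L,R)\ge\Delta$, where $\Delta=c'/\sqrt{\log(144N)}$. For $r\in[0,\Delta)$, the set $Z=\{v:d_x(v,L)\le r\}$ contains $L$ and avoids $R$. By \eqref{eq:length}, for uniformly random $r$ it divides $e$ with probability at most $\ell_x(e)/\Delta$. The best threshold therefore satisfies $c(\delta(Z)\cap F)\le\vol_x(F)/\Delta$.
\end{proof}

\end{document}
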